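\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem*{theoremFMT}{First Main Theorem}
\newtheorem*{theoremSMT}{Second Main Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\GG}{\mathbf{G}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\LG}{{}^L\hat{G}}
\newcommand{\LH}{{}^L\hat{H}}
\newcommand{\cgG}{{}^c\hat{G}}
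\newcommand{\cgH}{{}^c\hat{H}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Functoriality, wall-crossing, and the Brauer homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Treumann and Venkatesh lift mod $p$ automorphic forms from $\GG^\sigma$ to $\GG$ when $\sigma$ has order $p$, and show case by case that the lift is functorial. We give short proofs of both theorems. The homomorphism of dual groups is written down by one formula, which also covers the cases they left open.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Fix a prime $p$ and put $k=\overline{\F}_p$. Let $\GG$ be a semisimple group over a number field $F$, and $\sigma$ an $F$-automorphism of order $p$ whose fixed group $\HH$ is connected. Treumann and Venkatesh \cite{TV} define, at all but finitely many places (the ``$\sigma$-good'' ones), a homomorphism $\br$ from the spherical Hecke algebra of $\GG$ over $k$ to that of $\HH$. It is recalled in \S\ref{sec:brauer}. Their first theorem \cite[5.8]{TV} says that it transfers Hecke eigenvalues:

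\begin{theoremFMT}
Let $K$ be a sufficiently small $\sigma$-stable level for $\GG$, let $U=K^\sigma$, and let $V$ be a set of $\sigma$-good places. If a character $\chi$ of $\cH(H_V,U_V)$ occurs in $H^*([H]_U;k)$, then $\chi\circ\br$ occurs in $H^*([G]_K;k)$.
\end{theoremFMT}

\subsection{Functoriality}
Put $\Gamma=\mathrm{Gal}(\overline F/F)$, and form dual groups over $k$. A homomorphism of $L$-groups over $\Gamma$ is \emph{$\sigma$-dual} if it induces $\br$, through the Satake isomorphisms, at almost every place. The same definition applies to $c$-groups, the variant of $L$-groups for which the Satake isomorphism needs no square roots (\S\ref{sec:satake}).

\begin{theoremSMT}
\textup{(a)} There is a $\sigma$-dual homomorphism $\cgH\to\cgG$.

\textup{(b)} If $\GG$ is simply connected and $\HH$ is semisimple, there is a $\sigma$-dual homomorphism $\LH\to\LG$ with respect to the canonical pseudoroots.

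In both cases it induces $\br$ at every $\sigma$-good place.
\end{theoremSMT}

Part (b) is \cite[9.1]{TV} with its three exceptions of type $\mathrm E_6$ removed. Part (a) answers the question at the end of \cite[\S7]{TV}.

\subsection{Discussion}
Most of \cite{TV} is spent on the second theorem. That proof classifies the pairs $(\GG,\HH)$ and computes in each family. Ours uses no classification, and rests on the following observation.

The root hyperplanes of $\GG$ cut the dominant chamber of $\HH$ into smaller chambers. If the hyperplane of $\alpha$ is one of the cuts, then $\sigma$ acts on $\mathfrak g_\alpha$ by a nontrivial $p$th root of unity $\zeta^{m}$. The exponent $m$ is an element of $k^*$, so it can serve as a matrix entry in $\hat G$. To the crossing of this wall we attach the matrix
\[
\begin{pmatrix}0&-m^{-1}\\ m&0\end{pmatrix}
\]
in the corresponding $\SL_2$. Multiplying along a path from a chamber $C$ to a chamber $C'$ gives an element $n_{C'C}\in\hat G$. Each simple root $\SL_2$ of $\hat H$ has an evident map to $\hat G$ when seen from a chamber bordering its wall. The elements $n_{C'C}$ carry these maps to a single chamber $C$, where they glue to $\psi_C:\hat H\to\hat G$. The $\sigma$-dual homomorphism is
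\[
x\gamma\longmapsto\psi_C(x)\,n_{C,\gamma C}\,\gamma\qquad(x\in\hat H,\ \gamma\in\Gamma).
\]
The comparison of Frobenius classes comes down to one identity of $2\times2$ matrices.

For the first theorem we keep the Smith-theoretic idea of \cite{TV}, but follow a single Hecke operator through Smith's exact sequences \cite[III.3]{Bredon}. This replaces two spectral sequences by an induction. The fixed locus is handled by a covering argument, in place of nonabelian cohomology and reduction theory.

The closest later work is that of Feng \cite{Feng}, who gave the first uniform construction of $\sigma$-dual homomorphisms. He works over a local field and categorifies $\br$, using Smith--Treumann localization on affine Grassmannians, the geometric Satake equivalence and Tannakian reconstruction. This also yields compatibility with the Fargues--Scholze correspondence, about which we say nothing. Cotner and Feng \cite{CF} partially compute those homomorphisms. For inner $\sigma$, the subgroup $\hat H\subset\hat G$ appears in \cite{T}.

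Several of our ingredients are borrowed. The formula for $n_{C'C}$ is modelled on the Langlands--Shelstad correction of Tits lifts by $a$-data \cite[\S2]{LS}, with the exponents $m$ as $a$-data on the dual side. The gluing lemma is Steinberg's \cite{St99}. The argument of Proposition \ref{prop:frob} adapts Kostant's conjugation of a regular semisimple element into a slice \cite{Ko}; such conjugations also describe equivariant localization on the affine Grassmannian \cite{YZ}. Section \ref{sec:brauer}, the remark on levels in \S\ref{ss:level}, and the use of a $\sigma$-stable parabolic in \S\ref{ss:end} are condensed from \cite{TV}. We take from \cite{TV} without proof only what is needed to state the theorems, namely the definitions and the form of the Satake isomorphism.

\subsection{Plan of the paper}
Sections \ref{sec:brauer} and \ref{sec:smith} prove the first theorem. Section \ref{sec:satake} normalizes Satake parameters. Sections \ref{sec:chambers} and \ref{sec:glue} construct the homomorphism, and \S\ref{sec:frob} proves that it is $\sigma$-dual.

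\section{Notation}

\subsection{Levels}
Write $G_v=\GG(F_v)$ and $H_v=\HH(F_v)$. A level is a compact open subgroup $K=\prod K_v$ of $\GG(\A_{\mathrm f})$. We take it $\sigma$-stable and put $U=K^\sigma$. Fix a $\sigma$-stable maximal compact subgroup $K_\infty\subset\GG(F\otimes\mathbf R)$ such that $U_\infty=K_\infty^\sigma$ is maximal compact in $\HH(F\otimes\mathbf R)$. Put
\[
X=\GG(\A)/K_\infty K,\quad Y=\HH(\A)/U_\infty U,\quad [G]_K=\GG(F)\backslash X,\quad [H]_U=\HH(F)\backslash Y.
\]
``Sufficiently small'' means that $\GG(F)$ acts freely on $X$. Then $[G]_K$ is a manifold with finite-dimensional homology \cite{BS}. All coefficients are in $k$.

\subsection{Hecke algebras}
The algebra $\cH(G_v,K_v)$ consists of the $G_v$-invariant $k$-valued functions on $G_v/K_v\times G_v/K_v$ supported on finitely many orbits. The product is $(hh')(x,z)=\sum_yh(x,y)h'(y,z)$. It is commutative when $K_v$ is hyperspecial. For a set $V$ of finite places, a subscript $V$ denotes the restricted product over $V$. A character \emph{occurs} in a module if it has a nonzero eigenvector there.

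\subsection{Dual groups}\label{ss:dual}
The group $\hat G$ is pinned over $\F_p$, with maximal torus $\hat T$. We view the pinning as a homomorphism $\varphi_i:\SL_2\to\hat G$ for each simple root. Characters of a Borel subgroup of $\GG$ are cocharacters of $\hat T$. An example is $\Sigma_G$, the sum of the positive roots of $\GG$.

Put $\dot s_i=\varphi_i\mat0{-1}10$. We use two facts about Tits lifts \cite[\S9.3]{Sp}. The product of the $\dot s_i$ along a reduced word for $w$ depends only on $w$; call it $\dot w$. If $w$ takes the $i$th simple root to the $j$th, then $\Ad(\dot w)\varphi_i=\varphi_j$.

\subsection{Fixed groups}\label{ss:fixed}
We use the following results of Steinberg (\cite[\S\S7--8]{St68}; see also \cite[1.8]{DM}). Let $\theta$ be an automorphism of a connected reductive group $R$ over an algebraically closed field. Suppose it preserves a Borel subgroup and a maximal torus $T$ in it; such a pair exists if $\theta$ has finite order and the characteristic is $0$. Then $(R^\theta)^\circ$ is reductive with maximal torus $(T^\theta)^\circ$, and the centralizer of that torus in $R$ is $T$. Here fixed groups carry their reduced structure.

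\section{The Brauer homomorphism}\label{sec:brauer}

\subsection{Definition}
A finite place $v\nmid p$ is \emph{$\sigma$-good} if $K_v$ and $U_v$ are hyperspecial and $(G_v/K_v)^\sigma=H_v/U_v$. Let $V$ be a set of such places. Restriction of functions gives a map
\[
\Br:\cH(G_V,K_V)^\sigma\to\cH(H_V,U_V).
\]
It is multiplicative, because a $\sigma$-invariant sum in $k$ equals the sum of its terms at fixed points.

Put $\Nm h=h\cdot\sigma(h)\cdots\sigma^{p-1}(h)$. The cross terms in $\Nm(h+h')$ add up to an element $\sum_i\sigma^i(h'')$, which $\Br$ kills. So $\Br\circ\Nm$ is a ring homomorphism. The \emph{normalized Brauer homomorphism} is the $k$-algebra homomorphism with
\[
\br(h)=\Br(\Nm h)\qquad\text{for all $\F_p$-valued $h$.}
\]

\begin{prop}
All but finitely many places are $\sigma$-good.
\end{prop}

\begin{proof}
Only the condition on fixed points needs proof. The group $\GG$ acts by twisted conjugation on $Z=\{z\in\GG:z\,\sigma(z)\cdots\sigma^{p-1}(z)=1\}$. The normal space in $Z$ to the orbit of $z$ is $H^1(\mathbf Z/p,\mathfrak g)=0$, where $\mathbf Z/p$ acts through $\Ad(z)\sigma$. So all orbits are open, hence closed. Thus $g\mapsto g^{-1}\sigma(g)$ makes $\GG$ an $\HH$-torsor over a closed subvariety of $\GG$. This remains true over $\OO_v$ for almost all $v$, with $\HH$ smooth with connected fibres and $K_v=\GG(\OO_v)$.

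If $gK_v$ is fixed, then $g^{-1}\sigma(g)$ is an $\OO_v$-point of this closed subscheme. By Lang's theorem and Hensel's lemma it equals $\kappa^{-1}\sigma(\kappa)$ for some $\kappa\in K_v$. Then $g\kappa^{-1}\in H_v$.
\end{proof}

\section{Smith theory on locally symmetric spaces}\label{sec:smith}

Let $K$ be sufficiently small and put $M=[G]_K$.

\begin{lemma}\label{lem:comp}
The natural map identifies $[H]_U$ with a union of components of $M^\sigma$.
\end{lemma}

\begin{proof}
If $g\in\GG(F)$ carries one point of $Y\subset X^\sigma$ to another, then so does $\sigma(g)$, and $g=\sigma(g)$ by freeness. This proves injectivity. Give $X$ a Riemannian metric invariant under $\GG(\A)$ and $\sigma$. The tangent space of $Y$ is the $\sigma$-fixed part of that of $X$, so $[H]_U\to M^\sigma$ is a local isometry. Its source is complete. Hence each component of the source covers a component of the target.
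\end{proof}

\begin{prop}\label{prop:smith}
If $h\in\cH(G_V,K_V)^\sigma$ kills $H_*(M)$, then $\Br(h)$ is nilpotent on $H_*([H]_U)$.
\end{prop}

\begin{proof}
Let $\cS$ and $\cS'$ be the singular chain complexes of $M$ and $M^\sigma$. A simplex of $M$ is the $\GG(F)$-orbit $[s,x]$ of a simplex of $X$. Here $x\in G_V/K_V$ is its constant component at $V$, and $s$ is its component away from $V$. The Hecke action is $[s,x]\mapsto\sum_yh(x,y)[s,y]$, and it commutes with $\sigma$.

Let $\tau,\tau'$ be $1-\sigma$ and $\sum_i\sigma^i=(1-\sigma)^{p-1}$, in either order. Since $\sigma$ permutes freely the simplices outside $\cS'$, we have an equality of complexes
\begin{equation}\label{eq:smith}
\ker(\tau|\cS)=\tau'\cS\oplus\cS'.
\end{equation}
So $h$ acts on $\cS'=\ker\tau/\tau'\cS$. Suppose $[s,x]$ comes from $Y$. In $\sum_yh(x,y)[s,y]$, the terms with $\sigma y\neq y$ add up to an element of $(\sum_i\sigma^i)\cS\subset\tau'\cS$. The other terms have $y\in H_V/U_V$. Thus $h$ acts on the chains of $[H]_U$ by $\Br(h)$. By Lemma \ref{lem:comp}, $H_*([H]_U)$ injects into $H_*(\cS')$, so it suffices to show that $h$ is nilpotent there.

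First, $H_i(\tau\cS)=0$ for $i>\dim M$. Indeed $\tau\cS\cong\tau(\cS/\cS')$. An equivariant triangulation of $M$ \cite{Il} makes $\cS/\cS'$ quasi-isomorphic to the relative simplicial chain complex. Both are nonnegatively graded complexes of free $k[\sigma]$-modules, so they are homotopy equivalent over $k[\sigma]$.

Now suppose that $h$ is nilpotent on $H_{i+1}(\tau\cS)$ for both choices of $\tau$. The exact sequence
\[
H_{i+1}(\tau\cS)\to H_i(\ker\tau)\to H_i(\cS)
\]
shows that $h$ is nilpotent on $H_i(\ker\tau)$. By \eqref{eq:smith}, this module has $H_i(\tau'\cS)$ as a submodule and $H_i(\cS')$ as a quotient. Descending induction on $i$ finishes the proof.
\end{proof}

\subsection{Proof of the First Main Theorem}
Let $I\subset\cH(G_V,K_V)$ be the annihilator of $H_*(M)$. It is spanned by $\F_p$-valued elements, since the action is defined over $\F_p$. For such an element $h$, Proposition \ref{prop:smith} applies to its multiple $\Nm h$ and gives $\chi(\br\,h)=0$. So $\chi\circ\br$ is a character of $\cH(G_V,K_V)/I$. This commutative algebra acts faithfully on the finite-dimensional space $H^*(M)$, so each of its characters occurs there.\qed

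\subsection{Other levels}\label{ss:level}
The theorem lifts an eigenclass of any level $U_0$ for $\HH$, after finitely many places are discarded. At those places choose $K_v$ small and normalized by $U_{0,v}$ and $\sigma$. Then $K$ is sufficiently small and $U$ is normal in $U_0$. By the Hochschild--Serre spectral sequence, a Hecke operator killing $H^*([H]_U)$ is nilpotent on each orbifold cohomology group $H^n([H]_{U_0})$. So a character occurring at level $U_0$ also occurs at level $U$.

\section{Satake parameters}\label{sec:satake}

This section applies to $\HH$ as well as to $\GG$.

\subsection{The $c$-group}
Let $\epsilon:\Gamma\to\F_p^*$ be the cyclotomic character. From now on, $\gamma\in\Gamma$ acts on $\hat G$ by its usual action on $\hat T$ and by
\begin{equation}\label{eq:action}
\gamma\left(\varphi_i\begin{pmatrix}a&b\\c&d\end{pmatrix}\right)
=\varphi_{\gamma i}\begin{pmatrix}a&\epsilon(\gamma)^{-1}b\\ \epsilon(\gamma)c&d\end{pmatrix}.
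\end{equation}
This is the pinned action followed by conjugation by $\Sigma_G(z)^{-1}$, where $z^2=\epsilon(\gamma)$. Put $\cgG=\hat G\rtimes\Gamma$ for this action. The map $g\gamma\mapsto(g\Sigma_G(z)^{-1},\gamma,z)$ identifies it with the $c$-group of \cite[7.8]{TV}; compare \cite{Zhu}.

One says that $\GG$ has a \emph{canonical pseudoroot} if $p=2$ or $\Sigma_G$ is divisible by $2$. In the first case $\cgG=\LG$. In the second there is an isomorphism
\begin{equation}\label{eq:cL}
\cgG\xrightarrow{\ \sim\ }\LG,\qquad g\gamma\mapsto g\cdot(\tfrac12\Sigma_G)(\epsilon(\gamma))^{-1}\rtimes\gamma.
\end{equation}

\subsection{The Satake isomorphism}
Let $v\nmid p$ with $K_v$ hyperspecial. Let $q$ be the size of the residue field, $\gamma$ an arithmetic Frobenius, $\BB$ a Borel subgroup over $F_v$, and $o\in G_v/K_v$ the base point. An element $t\in(\hat T^\gamma)^\circ$ is a product $\prod_j\mu_j(z_j)$, with $z_j\in k^*$ and $\mu_j$ an $F_v$-rational character of $\BB$. It defines a function on $G_v/K_v=\BB(F_v)o$ by
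\begin{equation}\label{eq:ft}
f_t(bo)=\prod_jz_j^{\log_q|\mu_j(b)|}.
\end{equation}
This is the spherical vector of an unnormalized principal series, so it is a Hecke eigenfunction.

The Satake isomorphism $h\mapsto\hat h$ identifies $\cH(G_v,K_v)$ with the ring of regular functions on $\hat G\gamma\subset\cgG$ invariant under $\hat G$-conjugation (\cite[\S7]{TV}, \cite{Zhu}). Such a function is determined by its values on $(\hat T^\gamma)^\circ\gamma$, and $\hat h$ is the one that records the eigenvalues:
\begin{equation}\label{eq:satake}
\hat h(t\gamma)=\sum_yh(o,y)f_t(y).
\end{equation}
Under \eqref{eq:cL} this becomes the Satake isomorphism for $\LG$ with the canonical pseudoroot.\footnote{Our sign makes the modulus character correspond to $\Sigma_G(q)$, as in \cite[7.4]{TV}. To pass to the opposite normalization of class field theory, conjugate the final homomorphism by the pinned Chevalley involutions of $\LH$ and $\LG$.}

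\section{Construction of the homomorphism 1: chambers}\label{sec:chambers}

\subsection{Tori and the Galois action}
Work over $\overline F$. Fix a maximal torus and Borel subgroup $\bS\subset\BB_H$ of $\HH$. By \S\ref{ss:fixed}, the centralizer $\TT$ of $\bS$ is a maximal torus of $\GG$. Let $\Phi$ be its set of roots. The Weyl group $W_H$ of $\HH$ acts on $\TT$ through the Weyl group of $\GG$ and commutes with $\sigma$.

For $\gamma\in\Gamma$ there is $g\in\HH(\overline F)$, unique modulo $\bS$, such that $\Ad(g)\circ\gamma$ preserves $(\bS,\BB_H)$. This defines an action of $\Gamma$ on $X^*(\TT)$ with finite image, commuting with $\sigma$. Up to canonical isomorphism, these data do not depend on $(\bS,\BB_H)$. Fix an inner product on $X_*(\TT)\otimes\mathbf R$ invariant under $\sigma$, $\Gamma$ and the Weyl group of $\GG$.

Let $E=X_*(\bS)\otimes\mathbf R$, the subspace fixed by $\sigma$, and let $D\subset E$ be the open dominant chamber of $\HH$. No root in $\Phi$ vanishes on $E$. The kernels of these roots divide $D$ into a set $\cC$ of \emph{chambers}, permuted by $\Gamma$.

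Each $C\in\cC$ determines a $\sigma$-stable Borel subgroup $\BB_C\supset\TT$, and hence an isomorphism $X^*(\TT)\to X_*(\hat T)$, written $\mu\mapsto\mu_C$. By the definition of the Galois action on $\hat T$,
\begin{equation}\label{eq:galmu}
\gamma(\mu_C)=(\gamma\mu)_{\gamma C}.
\end{equation}
If $\alpha\in\Phi$ is simple for $C$, write $\varphi_{\alpha,C}$ for the $\varphi_i$ with coroot $\alpha_C$. When $p=2$, every coroot $\alpha_C$ belongs to a unique root homomorphism $\SL_2\to\hat G$ defined over $\F_2$, and we use the same notation for it.

\subsection{Exponents}\label{ss:exp}
Fix a primitive $p$th root of unity $\zeta\in\overline F$. If $\sigma\alpha=\alpha$, then $\sigma$ acts on the root space $\mathfrak g_\alpha$ by $\zeta^{m_\alpha}$ with $m_\alpha\in\F_p$. For $\sigma$-fixed roots we have
\begin{equation}\label{eq:m}
m_{-\alpha}=-m_\alpha,\quad m_{\alpha+\beta}=m_\alpha+m_\beta,\quad m_{w\alpha}=m_\alpha,\quad m_{\gamma\alpha}=\epsilon(\gamma)m_\alpha,
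\end{equation}
where $\alpha+\beta\in\Phi$, $w\in W_H$ and $\gamma\in\Gamma$. The first two hold because $\sigma$ preserves brackets. The last two hold because $\sigma$ commutes with $\HH$ and with the semilinear action of $\Gamma$.

Call $\alpha\in\Phi$ \emph{interior} if its kernel meets $D$. \emph{An interior root is fixed by $\sigma$ and has $m_\alpha\neq0$.} Otherwise $\sum_i\sigma^i$ would be injective on $\mathfrak g_\alpha$. Then $\alpha|_\bS$ would be a root of $\HH$, whose kernel misses $D$.

A $\sigma$-fixed root is determined by its restriction to $E$. So two adjacent chambers in $\cC$ are separated by just one pair $\pm\alpha$, and the member positive on either chamber is simple for it.

\subsection{Wall-crossing}
For $C,C'\in\cC$, let $\Phi(C,C')$ be the set of roots positive on $C$ and negative on $C'$. They are all interior. Let $w_{C'C}$ be the element of the Weyl group of $\hat G$ taking each $\mu_C$ to $\mu_{C'}$. Its length is $|\Phi(C,C')|$. Define
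\begin{equation}\label{eq:n}
n_{C'C}=\dot w_{C'C}\prod_{\beta\in\Phi(C,C')}\beta_C(m_\beta)\ \in\hat G(\F_p).
\end{equation}
If $\Phi(C,C')=\{\alpha\}$, this reads
\begin{equation}\label{eq:adj}
n_{C'C}=\varphi_{\alpha,C}\begin{pmatrix}0&-m_\alpha^{-1}\\ m_\alpha&0\end{pmatrix}.
\end{equation}

\begin{lemma}\label{lem:cocycle}
We have $n_{C''C'}\,n_{C'C}=n_{C''C}$ and $\gamma(n_{C'C})=n_{\gamma C',\gamma C}$.
\end{lemma}

\begin{proof}
In \eqref{eq:adj}, exchanging $C$ and $C'$ keeps the $\SL_2$ and negates $m_\alpha$, which inverts the matrix. So $n_{CC'}=n_{C'C}^{-1}$ for adjacent chambers.

As $D$ is convex, any two chambers are joined by a chain of adjacent ones. It is therefore enough to prove the first identity when $C'$ and $C''$ are adjacent. Exchanging these two if necessary, we may assume that $\Phi(C,C'')=\Phi(C,C')\sqcup\Phi(C',C'')$. Then lengths add, the Tits lifts multiply, and the identity follows from \eqref{eq:n}.

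The second identity now reduces to adjacent chambers. There it follows from \eqref{eq:adj}, \eqref{eq:action} and $m_{\gamma\alpha}=\epsilon(\gamma)m_\alpha$.
\end{proof}

\section{Construction of the homomorphism 2: gluing}\label{sec:glue}

Let $N=\sum_i\sigma^i:\TT\to\bS$ be the norm, and $\hat S$ the pinned torus of $\hat H$. The \emph{dual norm} $\hat N_C:\hat S\to\hat T$ is given on cocharacters by $\mu\mapsto(\mu\circ N)_C$. We extend it to $\hat H$ one simple root at a time.

\subsection{Simple roots of $\HH$}
Let $a$ be a simple root of $\HH$, with reflection $s_a\in W_H$. Let $\Phi_a\subset\Phi$ consist of the roots restricting to positive multiples of $a$. Say that $C\in\cC$ \emph{borders} $a$ if $\ker a$ is a wall of $C$. Such chambers exist.

If $C$ borders $a$, then $\Phi_a$ is the set of positive roots of a Levi subgroup that is standard for $\BB_C$. Its simple roots form a single $\sigma$-orbit, because distinct orbits of simple roots have linearly independent restrictions to $E$. A Dynkin diagram is a forest, so this Levi has type $\mathrm A_1$, type $\mathrm A_1^p$, or (only if $p=2$) type $\mathrm A_2$.

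Let $O_a$ be the set of highest roots of its components. Put $d_a=p$ in type $\mathrm A_1$ and $d_a=1$ otherwise. Then
\begin{equation}\label{eq:norm}
a\circ N=d_a\sum_{\alpha\in O_a}\alpha,\qquad N\alpha^\vee=d_a\,a^\vee\quad(\alpha\in O_a).
\end{equation}
Indeed, a simple root $\beta\in\Phi_a$ restricts to $a$. This is clear in type $\mathrm A_1$; in the other types $\sigma\beta\neq\beta$, so $\beta|_\bS$ is a root of $\HH$. Hence $a\circ N=\sum_i\sigma^i\beta$, which is the first formula. In the second, both sides are perpendicular to $\ker a$ in $E$, and both pair with $a$ to give $2d_a$.

For $C$ bordering $a$, define $\phi_{a,C}:\SL_2\to\hat G$ by
\[
\phi_{a,C}(g)=\prod_{\alpha\in O_a}\varphi_{\alpha,C}(g^{[d_a]}).
\]
Here $g^{[d]}$ is $g$ with its entries raised to the power $d$. The factors commute with each other.

\begin{lemma}\label{lem:border}
If $C$ and $C'$ both border $a$, then $\Ad(n_{C'C})\phi_{a,C}=\phi_{a,C'}$.
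\end{lemma}

\begin{proof}
We show that $\Ad(n_{C'C})\varphi_{\alpha,C}=\varphi_{\alpha,C'}$ for $\alpha\in O_a$. For $p=2$ this follows from uniqueness over $\F_2$. For odd $p$, the root $\alpha$ is simple for both chambers. By \S\ref{ss:dual} and \eqref{eq:n}, it remains to see that
\[
\prod_{\beta\in\Phi(C,C')}m_\beta^{\langle\beta,\alpha^\vee\rangle}=1.
\]
Passing from $C$ to $s_aC$, or from $C'$ to $s_aC'$, changes only the signs of $\pm\Phi_a$. So $s_a$ permutes $\Phi(C,C')$. It preserves $m_\beta$, and it negates the exponent, since $p\langle\beta,\alpha^\vee\rangle=\langle\beta,N\alpha^\vee\rangle=d_a\langle\beta,a^\vee\rangle$. Thus each $s_a$-orbit contributes $1$.
\end{proof}

By Lemmas \ref{lem:cocycle} and \ref{lem:border}, there is a unique way to define $\phi_{a,C}$ for all $C\in\cC$ so that the formula of Lemma \ref{lem:border} always holds.

Let $\hat H_a\subset\hat H$ be the standard Levi subgroup with roots $\pm a^\vee$. It is the quotient of $\SL_2\rtimes\hat S$ that identifies the diagonal torus of $\SL_2$ with its image under the coroot $a$. By the second formula in \eqref{eq:norm}, $\phi_{a,C}$ and $\hat N_C$ define a homomorphism on $\SL_2\rtimes\hat S$. By the first, it descends to
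\[
\psi_{a,C}:\hat H_a\to\hat G.
\]
Let $U_{\pm a}\subset\hat H_a$ be the two root subgroups.

\begin{lemma}\label{lem:commute}
For distinct simple roots $a,b$ of $\HH$, the groups $\psi_{a,C}(U_a)$ and $\psi_{b,C}(U_{-b})$ commute.
\end{lemma}

\begin{proof}
Let $\theta$ be the pinned automorphism of $\hat G$ induced by $\sigma$, so that $\theta(\mu_C)=(\sigma\mu)_C$ for every $C$. It fixes the elements \eqref{eq:adj}, and therefore all the maps $\psi_{a,C}$. By \S\ref{ss:fixed}, $J=(\hat G^\theta)^\circ$ is reductive, and $\hat N_C$ is an isogeny onto its maximal torus. Pull back characters of this torus to $X^*(\hat S)\subset E$. Then every root of $J$, being a weight of $\Lie\hat G$, has the form $N\delta^\vee$ with $\delta\in\Phi$.

Our two groups are the root subgroups of $J$ for $A=d_aa^\vee$ and $B=-d_bb^\vee$. The reflections in these roots are $s_a$ and $s_b$, and the angle between $A$ and $B$ is not obtuse. In a root system of rank two, such a pair has no root $iA+jB$ with $i,j\geq1$, except in two situations: $A$ and $B$ are short, and are at $90^\circ$ in $\mathrm B_2$ or at $60^\circ$ in $\mathrm G_2$. In those situations $A+B$ is the only such root. The constant in Chevalley's commutator formula is then $\pm r$, where $r=2$ or $3$ is the order of $w=s_as_b$. We show that $r=0$ in $k$.

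Write $A+B=N\delta^\vee$. Then $\delta|_E$ is proportional to $xa-yb$ with $x,y>0$, so $\delta$ is interior. In particular $\delta$ is fixed by $\sigma$, and $\delta^\vee=(A+B)/p$ lies in the plane rotated by $w$. Hence $\delta+w\delta+\dots+w^{r-1}\delta=0$. Now \eqref{eq:m} gives $rm_\delta=0$, while $m_\delta\neq0$.
\end{proof}

No further relations need to be checked. This is a general fact of Steinberg \cite{St99}, whose proof we include.

\begin{lemma}\label{lem:steinberg}
Let $R$ be a connected reductive group over $k$ with maximal torus $S$. For each simple root $a$, let $R_a=\langle S,U_a,U_{-a}\rangle$. Suppose a homomorphism $S\to\hat G$ is extended to each $R_a$, and that the images of $U_a$ and $U_{-b}$ commute for $a\neq b$. Then these maps extend uniquely to $R$.
\end{lemma}

\begin{proof}
Identify $S$ and the $R_a$ with their graphs in $R\times\hat G$, and let $R'$ be the smooth connected group they generate. We must show that the surjection $\pi:R'\to R$ is an isomorphism.

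Let $U^\pm\subset R'$ be generated by the $U_{\pm a}$, and let $\Omega$ be the closure of $U^-SU^+$. Then $U_aU_{-b_1}\cdots U_{-b_n}SU^+\subset\Omega$, by induction on $n$. Indeed, if $b_1\neq a$ the first two factors commute, and if $b_1=a$ their product lies in the closure of $U_{-a}SU_a$. So $\Omega$ is stable under all the generators, and $\Omega=R'$.

Let $\lambda$ be a regular dominant cocharacter of $S$. The three factors of the dense set $U^-SU^+$ lie in the three factors of the open cell $U_{R'}(-\lambda)\times Z_{R'}(\lambda)\times U_{R'}(\lambda)$ \cite[2.1.8]{CGP}. Hence $Z_{R'}(\lambda)=S$ and $U_{R'}(\lambda)=U^+$.

The weights of $S$ on $\ker d\pi$ are stable under the Weyl group of $R$. As $d\pi$ is injective on $\Lie S$, none of them vanishes on a regular cocharacter, so each is proportional to a root of $R$. If $\ker d\pi\neq0$, one of them is therefore a positive multiple of a simple root $a$. Its weight space lies in $\Lie U^+$. Take a dominant cocharacter that vanishes on $a$ and on no other simple root. It contracts $U^+$ onto $U_a$, so the weight space lies in $\Lie U_a$. But $d\pi$ is injective there.

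Thus $\ker\pi$ is \'etale, hence central. It lies in $Z_{R'}(\lambda)=S$, and so is trivial.
\end{proof}

\subsection{The homomorphism}
Lemmas \ref{lem:commute} and \ref{lem:steinberg} give $\psi_C:\hat H\to\hat G$ extending $\hat N_C$ and the $\psi_{a,C}$. We have
\[
\psi_{C'}=\Ad(n_{C'C})\circ\psi_C,\qquad\gamma\circ\psi_C=\psi_{\gamma C}\circ\gamma.
\]
The first formula holds by construction. The second holds on $\hat S$ by \eqref{eq:galmu}. To check it on the $\SL_2$ attached to $a$, we may assume by Lemma \ref{lem:cocycle} that $C$ borders $a$. It then follows from \eqref{eq:action} for $\hat H$ and $\hat G$, since $\epsilon(\gamma)^{d_a}=\epsilon(\gamma)$. (In type $\mathrm A_2$, use uniqueness over $\F_2$.)

Together with Lemma \ref{lem:cocycle}, these formulas show that
\begin{equation}\label{eq:Psi}
\Psi_C:\cgH\to\cgG,\qquad x\gamma\mapsto\psi_C(x)\,n_{C,\gamma C}\,\gamma
\end{equation}
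is a homomorphism over $\Gamma$, and that $\Psi_{C'}=\Ad(n_{C'C})\circ\Psi_C$. So its conjugacy class is independent of $C$, and we may compute with a different chamber at each place.

\section{Construction of the homomorphism 3: Frobenius classes}\label{sec:frob}

\subsection{A Levi subgroup}\label{ss:levi}
Fix $\gamma\in\Gamma$. By averaging, $E^\gamma$ meets $D$. Choose a cocharacter $\lambda\in E^\gamma\cap D$ such that every root vanishing on $\lambda$ vanishes on $E^\gamma$. Let $\Phi_\lambda$ be the set of these roots. They are all interior.

In this section we consider only chambers whose closure contains $\lambda$. They are permuted by $\gamma$, and any two are joined by a chain of them that crosses only roots in $\Phi_\lambda$. So $\{\alpha_C:\alpha\in\Phi_\lambda\}$ is independent of $C$. It is the set of coroots of a $\gamma$-stable standard Levi subgroup $\hat L\subset\hat G$. Let $\hat U^+$ and $\hat U^-$ be the upper and lower maximal unipotent subgroups of $\hat L$.

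\begin{prop}\label{prop:frob}
The element $n_{C,\gamma C}\,\gamma$ is $\hat U^+$-conjugate to an element of $\hat U^-\gamma$. Consequently, for $z$ in the centre of $\hat L$, every invariant regular function on $\hat G\gamma$ takes the same value at $z\,n_{C,\gamma C}\,\gamma$ and at $z\gamma$.
\end{prop}

\begin{proof}
Let $\mathfrak l$ be the Lie algebra of the simply connected cover of the derived group of $\hat L$, with Chevalley generators $e_i,h_i,f_i$. The $h_i$ form a basis of its Cartan subalgebra. Both $\hat L$ and $\gamma$ act on $\mathfrak l^*$.

By \eqref{eq:m}, there is a functional $\xi_C\in\mathfrak l^*$ that vanishes on the root spaces and takes the value $m_\alpha$ on the coroot $\alpha_C$, for every $\alpha\in\Phi_\lambda$. Let $\eta\in\mathfrak l^*$ be $1$ on each $f_i$, and $0$ on the other root spaces and on the Cartan subalgebra. By \eqref{eq:m} and \eqref{eq:action},
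\begin{equation}\label{eq:xi}
n_{C'C}\,\xi_C=\xi_{C'},\qquad\gamma\xi_C=\epsilon(\gamma)^{-1}\xi_{\gamma C},\qquad\gamma\eta=\epsilon(\gamma)^{-1}\eta.
\end{equation}

\emph{Step 1. There is a unique $u_C\in\hat U^+(k)$ with $u_C\xi_C=\xi_C+\eta$.}
The group $\hat U^+$ acts on the affine space of functionals that agree with $\xi_C$ on the upper Borel subalgebra. This space has dimension $\dim\hat U^+$. Write $u\neq1$ as a product of root elements, and take a root of least height whose coordinate $s$ is nonzero. If $\alpha_C$ is its coroot, then $u\xi_C$ takes the value $-sm_\alpha\neq0$ on the opposite root vector. So $\xi_C$ has trivial stabilizer in $\hat U^+(k)$, and its orbit is dense. Orbits of unipotent groups on affine varieties are closed, so the orbit is the whole space.

By uniqueness and \eqref{eq:xi}, we have $\gamma(u_C)=u_{\gamma C}$.

\emph{Step 2. We have $u_{C'}\,n_{C'C}\,u_C^{-1}\in\hat U^-$.}
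By Lemma \ref{lem:cocycle} we may assume $\Phi(C,C')=\{\alpha\}$. Put $m=m_\alpha$ and $\varphi_i=\varphi_{\alpha,C}$, and write $x(s)=\varphi_i\mat1s01$ and $y=\varphi_i\mat10m1$. We claim that
\[
y(\xi_C+\eta)=\xi_{C'}+\eta.
\]
Indeed, $\Ad(y^{-1})$ sends $e_i$ to $e_i+mh_i-m^2f_i$, on which $\xi_C+\eta$ vanishes. It sends a Cartan element $h$ to $h-m\alpha^\vee(h)f_i$, on which $\xi_C+\eta$ takes the value $(s_i\xi_C)(h)=\xi_{C'}(h)$. It changes the other positive root vectors by positive root vectors, and the negative root vectors by non-simple negative ones. These changes are killed by $\xi_C+\eta$, which proves the claim.

So the element $y\,u_C\,n_{C'C}^{-1}$ takes $\xi_{C'}$ to $\xi_{C'}+\eta$. It also lies in $\hat U^+$. To see this, write $u_C=u'x(s)$, with $u'$ in the unipotent radical of the $i$th minimal parabolic of $\hat L$. That radical is normalized by $y$. Evaluating $u_C\xi_C$ at $f_i$ gives $s=-1/m$. Finally $y\,x(-1/m)=x(1/m)\,n_{C'C}$, because
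\[
\begin{pmatrix}1&0\\m&1\end{pmatrix}\begin{pmatrix}1&-1/m\\0&1\end{pmatrix}
=\begin{pmatrix}1&1/m\\0&1\end{pmatrix}\begin{pmatrix}0&-1/m\\m&0\end{pmatrix}.
\]
Step 1 now gives $y\,u_C\,n_{C'C}^{-1}=u_{C'}$, as required.

\emph{Step 3.} By the two previous steps,
\[
u_C\,(z\,n_{C,\gamma C}\,\gamma)\,u_C^{-1}=z\,(u_C\,n_{C,\gamma C}\,u_{\gamma C}^{-1})\,\gamma\ \in\ z\hat U^-\gamma.
\]
The cocharacter $-\Sigma_G$ commutes with $z\gamma$ and contracts $\hat U^-$ to the identity. So invariant regular functions are constant on $z\hat U^-\gamma$.
\end{proof}

\subsection{Proof of the Second Main Theorem, part (a)}\label{ss:end}
Let $v$ be $\sigma$-good, with Frobenius $\gamma$. Since $\HH$ is unramified at $v$, inertia acts trivially on $E$ and fixes every chamber, so \eqref{eq:Psi} is unramified at $v$. We may take $(\bS,\BB_H)$ to be defined over $F_v$. Then $\TT$ is defined over $F_v$ too, and $\gamma$ acts on its characters in the natural way.

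Choose $\lambda$ and $C$ as in \S\ref{ss:levi}. The parabolic subgroup $\PP\subset\GG$ attached to $\lambda$ is $\sigma$-stable and defined over $F_v$. It contains $\BB_H$ and $\BB_C$. As $\GG$ is quasisplit at $v$, it also contains a Borel subgroup defined over $F_v$.

Let $t=\prod_j\mu_j(z_j)\in(\hat S^\gamma)^\circ$, with $\mu_j\in X^*(\bS)^\gamma$, and put $z=\hat N_C(t)$. Each $\mu_j\circ N$ is fixed by $\sigma$ and $\gamma$, so the inner product identifies it with a vector of $E^\gamma$. It is therefore orthogonal to $\alpha^\vee$ for all $\alpha\in\Phi_\lambda$. This has two consequences.

First, $z$ is central in $\hat L$. By Proposition \ref{prop:frob}, every $h\in\cH(G_v,K_v)$ satisfies
\begin{equation}\label{eq:first}
\hat h(\Psi_C(t\gamma))=\hat h(z\gamma).
\end{equation}

Second, $\mu_j\circ N$ extends uniquely to a character of $\PP$. The extension is $\sigma$-invariant and $F_v$-rational, and it restricts to $\mu_j^p$ on $\BB_H$. With these characters, formula \eqref{eq:ft} for $f_z$ holds for all $b\in\PP(F_v)$. Hence $f_z$ is $\sigma$-invariant, and its restriction to $H_v/U_v$ is $f_t^p$. In particular, the character $h\mapsto\hat h(z\gamma)$ is $\sigma$-invariant. For $\F_p$-valued $h$, formula \eqref{eq:satake} now gives
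\begin{align*}
\hat h(z\gamma)^p=\widehat{\Nm h}(z\gamma)
&=\sum_{y\in G_v/K_v}(\Nm h)(o,y)\,f_z(y)\\
&=\sum_{y\in H_v/U_v}\br(h)(o,y)\,f_t(y)^p=\widehat{\br(h)}(t\gamma)^p.
\end{align*}
The third equality discards the free $\sigma$-orbits, and the fourth uses that $\br(h)$ is $\F_p$-valued.

Take $p$th roots and apply \eqref{eq:first}. The invariant functions $\hat h\circ\Psi_C$ and $\widehat{\br(h)}$ agree on $(\hat S^\gamma)^\circ\gamma$, hence on $\hat H\gamma$. By linearity this holds for all $h$.\qed

\subsection{Proof of the Second Main Theorem, part (b)}
By part (a) and \eqref{eq:cL}, it is enough to show that both groups have canonical pseudoroots. We may assume that $p$ is odd. Since $\GG$ is simply connected, $\Sigma_G$ is divisible by $2$.

Take the triangular decomposition $\mathfrak g=\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n$ given by any $C\in\cC$. Let a subscript $i\in\mathbf Z/p$ denote the $\zeta^i$-eigenspace of $\sigma$, and let $\delta_i$ be the sum of the weights of $\bS$ on $\mathfrak n_i$. Thus $\delta_0=\Sigma_H$ and $\sum_i\delta_i=\Sigma_G|_\bS$.

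The Killing form makes $\mathfrak n^-_i$ dual to $\mathfrak n_{-i}$, so $\bS$ acts on $\det\mathfrak g_i$ by $\delta_i-\delta_{-i}$. This character is trivial, since $\mathfrak g_i$ is a representation of the semisimple group $\HH$. Therefore
\[
\Sigma_H=\Sigma_G|_\bS-2(\delta_1+\dots+\delta_{(p-1)/2})
\]
is divisible by $2$.\qed

\begin{thebibliography}{99}

\bibitem{BS} A.~Borel and J.-P.~Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem{Bredon} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem{CF} S.~Cotner and T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals II: Fargues--Scholze's parametrization}, arXiv:2609.16387.

\bibitem{DM} F.~Digne and J.~Michel, \emph{Groupes r\'eductifs non connexes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{27} (1994), 345--406.

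\bibitem{Feng} T.~Feng, \emph{Modular functoriality in the local Langlands correspondence}, arXiv:2312.12542 (2026 revision).

\bibitem{Il} S.~Illman, \emph{Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group}, Math. Ann. \textbf{233} (1978), 199--220.

\bibitem{Ko} B.~Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. \textbf{48} (1978), 101--184.

\bibitem{LS} R.~Langlands and D.~Shelstad, \emph{On the definition of transfer factors}, Math. Ann. \textbf{278} (1987), 219--271.

\bibitem{Sp} T.~A.~Springer, \emph{Linear algebraic groups}, 2nd ed., Birkh\"auser, 1998.

\bibitem{St68} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem{St99} R.~Steinberg, \emph{The isomorphism and isogeny theorems for reductive algebraic groups}, J. Algebra \textbf{216} (1999), 366--383.

\bibitem{T} D.~Treumann, \emph{Smith theory and geometric Hecke algebras}, arXiv:1107.3798.

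\bibitem{TV} D.~Treumann and A.~Venkatesh, \emph{Functoriality, Smith theory, and the Brauer homomorphism}, Ann. of Math. \textbf{183} (2016), 177--228. Our numbering follows arXiv:1407.2346.

\bibitem{YZ} Z.~Yun and X.~Zhu, \emph{Integral homology of loop groups via Langlands dual groups}, Represent. Theory \textbf{15} (2011), 347--369.

\bibitem{Zhu} X.~Zhu, \emph{A note on integral Satake isomorphisms}, arXiv:2005.13056.

\end{thebibliography}

\end{document}
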